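\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
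\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathsf d}

\begin{document}
\title{Toda Systems, Periods, and Stability Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Seiberg-Witten periods of the periodic Toda system of any simply-laced type are the central charges of Bridgeland stability conditions on the 3-Calabi-Yau category of its BPS quiver, at every point of the Hitchin base off the discriminant. The same holds for the Hitchin systems of Argyres-Douglas type $(G,A_{M-1})$. This extends to these higher rank systems the passage from quadratic differentials to stability conditions found by Bridgeland and Smith. We construct the stability conditions explicitly along one curve in the base, and extend them to the whole base using a maximum principle for stable objects.
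\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to construct the stability conditions which are expected to govern the BPS spectrum of the periodic Toda system. The BPS spectrum of a Hitchin system has two proposed definitions. One counts finite webs drawn by a spectral curve \cite{GMN}, and the other counts stable representations of a quiver with potential \cite{ACC}. Williams \cite{Wil} compared the two points of view for the periodic Toda system of type $A_n$. He worked at the most symmetric point of the Hitchin base, where he determined the webs exactly and recovered from them a quiver $Q_n$. At a general point of the base it has not been known that the second definition makes sense. As the point moves, the periods leave any fixed half-plane and the quiver must be mutated. The mutations can accumulate, and for $n\geq 2$ the spectrum is expected to become wild \cite{GLM}. What is needed is a Bridgeland stability condition \cite{Bri}, on the 3-Calabi-Yau category $\CD$ of the quiver, whose central charge is given by the periods.

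Our main result, Theorem~\ref{thm:main}, shows that these stability conditions exist everywhere. Let $G$ be a simply-laced simple group. We consider the periodic Toda system of type $G$ and, for each $M\geq 2$, the Hitchin system of type $(G,A_{M-1})$. In type $A_{N-1}$ their spectral curves are
\[
x^N+b_1x^{N-2}+\dots+b_{N-1}=z+z^{-1}
\qquad\text{and}\qquad
x^N=y^M+(\text{terms of lower weight}),
\]
with differentials $x\,dz/z$ and $x\,dy$. In general a point $b$ of the base $B$ defines a threefold $X_b$ with a holomorphic volume form $\Omega$, which is smooth off a discriminant $\Delta$. We construct a holomorphic map from the universal cover of $B\smallsetminus\Delta$ to $\Stab(\CD)$ whose central charge is $\int\Omega$, and for which the monodromy acts by products of spherical twists. We also prove an estimate which is uniform up to the discriminant, including its singular points. For every regular function $\psi$ on the ambient space, semistable objects $E$ satisfy
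\[
\Bigl|\int_{[E]}\psi\,\Omega\Bigr|\leq C\,\Bigl|\int_{[E]}\Omega\Bigr|,
\]
where $C$ depends only on $\psi$ and on a bound for $b$.

For $G=SL_2$ the existence of such stability conditions is part of the theory of Bridgeland and Smith \cite{BS}; see also \cite{Ike,Hai}. Their construction rests on the trajectories of quadratic differentials. An analogue in higher rank has long been expected, and is discussed from different sides in \cite{KS14,Smi,HKS}. For the Toda system, particular chambers are described in \cite{ACC,CDM}, and attractor flows are studied in \cite{Wan}. As far as we know, the statement has not been proved for any of the above systems which cannot be rewritten in terms of quadratic differentials. In particular it was open for the Toda system of $SL_3$.

The proof has two parts and does not use trajectories. In Section~\ref{sec:curve} we treat one curve in $B$, along which the spectral curves of type $A$ are given by Chebyshev polynomials. On this curve the periods reduce to a single function of one variable, and the stability conditions can be written down by mutating a bipartite quiver. For the Toda system of type $A$ this is the scaling trajectory of Douglas and Shenker \cite{DS}. Chebyshev deformations were used to produce BPS quivers in \cite{CNV}, and the mutations involved are those of \cite{Kel}. Slices of stability manifolds with similar symmetry appear in \cite{DHL,BDG}.

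In Section~\ref{sec:hartogs} we translate this curve through the base. A stability condition can be deformed through a distance inverse to its support constant, so we need an a priori bound on that constant. Theorem~\ref{thm:max}, which holds in any triangulated category, says that its logarithm is plurisubharmonic. On each translate it is therefore bounded by its values on a large circle, where the translate is close to the original curve. This is Hartogs' method of analytic continuation, applied to stability conditions. The proof of Theorem~\ref{thm:max} borrows an induction on a quadratic form from \cite[Appendix~A]{BMS}.

In gauge-theoretic terms, $B$ is the Coulomb branch of pure $\mathcal N=2$ Yang-Mills theory with group $G$ \cite{MW}, or that of the $(G,A_{M-1})$ theory together with its masses and relevant couplings \cite{CNV}. Theorem~\ref{thm:main} says that the BPS quiver defines a spectrum at every nonsingular vacuum. Corollary~\ref{cor:massless} confirms that at a generic singular vacuum the only light states are those of the vanishing cycles. At the origin the stable objects match the webs found in \cite{Wil} (Example~\ref{ex:origin}). We do not prove that the invariants counting stable objects agree with counts of webs at other points.

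\section{Toda Systems and Quivers with Potential}\label{sec:curve}

\subsection{Hitchin Bases and their Threefolds}

In this section we introduce the threefolds and categories to be compared. The facts we use about stability conditions and about periods are collected in Appendices~\ref{app:stab} and~\ref{app:periods}.

Let $G$ be a simply-laced simple group of rank $n\geq 2$, with Cartan subalgebra $\fh$, Coxeter number $h$, Dynkin diagram $I$ and simple roots $\alpha_i$. Fix signs $\ep_i=\pm1$ which are opposite on adjacent vertices of $I$. Let
\[
f(x;u)=f_0(x)+\sum_{l=1}^n u_le_l(x),\qquad x\in\BC^3,
\]
be the versal deformation of the simple singularity of type $G$. It is weighted homogeneous of weight $h$, with $u_l$ of weight $d_l$. Here $e_n=1$, $d_n=h$, and $d_l<h$ for $l<n$.

Fix also $M\in\{2,3,\dotsc,\infty\}$. For finite $M$ let $C=\BC$, let $g$ be the Chebyshev polynomial with $g(\cos\beta)=\cos M\beta$, and let $J$ be the path graph with vertices $1,\dotsc,M-1$. For $M=\infty$ let $C=\BC/2\pi\BZ$, identified with $\BC^*$ by $z=e^{\ii y}$, let $g(y)=\cos y$, and let $J$ be the graph with vertices $0,1$ joined by two edges. In both cases the vertices of $J$ index the critical points of $g$, and the $j$th critical value is $\ep'_j=(-1)^j$.

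\begin{defn}
The base $B$ is the vector space of tuples $b=(b_1(y),\dotsc,b_n(y))$, where $b_l$ is a polynomial of degree less than $Md_l/h$ if $M$ is finite, and a constant if $M=\infty$. We set
\[
F_b=f(x;b(y))-g(y),\qquad X_b=\{F_b=0\}\subset Y=\BC^3\times C,\qquad \Omega=\Res\frac{dx\wedge dy}{F_b}.
\]
Let $\Delta\subset B$ be the hypersurface where $X_b$ is singular, $\dd$ a reduced equation for it, and $U=B\smallsetminus\Delta$. For $b\in U$ let $\Gamma_b=H_3(X_b,\BZ)$. For $\gamma\in\Gamma_b$ and a regular function $\psi$ on $Y$ we write
\[
\Pi_\psi(\gamma)=\int_\gamma\psi\,\Omega,\qquad Z_b(\gamma)=\Pi_1(\gamma).
\]
\end{defn}

\begin{example}
For $G=SL_N$ we may take $f_0=x_1^N+x_2x_3$. Then $X_b$ is a conic bundle over the $(x_1,y)$-plane which degenerates along the spectral curve $\Sigma_b$. The lattice $\Gamma_b$ is the kernel of $H_1(\Sigma_b,\BZ)\to H_1(C,\BZ)$, and up to a constant $Z_b$ is the period of $x_1\,dy$. For $M=\infty$ these are, after rescaling, the periodic Toda spectral curves of \cite{Wil}.
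\end{example}

\begin{defn}
Call $(i,j)\in I\times J$ even if $\ep_i\ep'_j=1$ and odd otherwise. The quiver $Q$ has vertex set $I\times J$ and an arrow for each edge of the product graph. Edges in the $J$-direction point from even to odd vertices, and edges in the $I$-direction point from odd to even vertices. We fix any nondegenerate potential $W$ on $Q$ \cite{DWZ}, and let $\CD$ be the associated 3-Calabi-Yau category.
\end{defn}

For $G=SL_{n+1}$ and $M=\infty$ this is the quiver $Q_n$, and we may take the potential $W_n$ of \cite{Wil}. Indeed, by the description of the path basis given there, any cycle can be slid to the last column, where it vanishes. So $W_n$ is rigid, hence nondegenerate.

Mutating $Q$ at all vertices of one parity yields $Q^{op}$. All arrows are reversed, and the new arrows created by the two mutated corners of each square cancel.

\begin{defn}\label{def:family}
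Let $\CE$ be the space of triples $(b,\kappa,\sigma)$, where $b\in U$, $\kappa:K_0(\CD)\to\Gamma_b$ is an isomorphism, and $\sigma\in\Stab(\CD)$ has central charge $Z_b\circ\kappa$. The group $\Sph(\CD)$ generated by spherical twists acts on $\CE$ over $U$. Given a continuous map $S\to U$, a \emph{family} over $S$ is a collection of local lifts to $\CE$ which cover $S$, and which on overlaps differ locally by elements of $\Sph(\CD)$. Local lifts differing in this way are regarded as the same.
\end{defn}

The space $\CE$ is Hausdorff and $\CE\to U$ is a local homeomorphism. Hence two families over a connected manifold which agree at one point agree everywhere. We use this repeatedly to glue families. We suppress $\kappa$ from the notation. For a finite list $\Psi$ of regular functions on $Y$, let $\Pi_\Psi$ be the vector of their periods, and define a function on $\CE$ by
\[
\Theta_\Psi=\sup\bigl\{\,|\Pi_\Psi(E)|/|Z_b(E)| : E\text{ semistable}\,\bigr\}.
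\]
It is invariant under $\Sph(\CD)$, so it is a single-valued function on any family.

\subsection{The Chebyshev Curve}

In this section we single out a curve in $B$ and compute the vanishing cycles and periods along it. Let $s_i>0$ satisfy $\sum_{i'\sim i}s_{i'}=2\cos(\pi/h)s_i$. Let $s'_j=\sin(\pi j/M)$, or $s'_j=1$ if $M=\infty$. On the plane cut along $(-\infty,-1]$ and $[1,\infty)$ we use the principal branch of $\arccos$, and set
\[
k_m(w)=\sin\Bigl(\frac{\arccos w}{m}\Bigr),\qquad k_\infty(w)=\arccos w.
\]

\begin{lemma}\label{lem:coxeter}
There are constants $\nu_1,\dotsc,\nu_n$ such that, with $u(r)=(\nu_lr^{d_l})_l$ and $f_r=f(-;u(r))$, the following holds for $r\neq0$.
\begin{enumerate}
\item The critical points of $f_r$ are nondegenerate and indexed by $I$, and the $i$th has critical value $\ep_ir^h$.
\item For $w$ in the cut plane, its vanishing cycle is the class $\alpha_i$ in $H_2(\{f_r=r^hw\})$, and the period of $\alpha_i$ is a fixed nonzero constant times $r\,s_i\,k_h(\ep_iw)$.
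\item Across the cut at $\ep=\pm1$, the class $\alpha_i$ changes to $-\alpha_i$ if $\ep_i=\ep$, and to $\alpha_i+\sum_{i'\sim i}\alpha_{i'}$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w=\cos\beta$, and define $t\in\fh$ by
\[
\alpha_i(t)=rs_i\sin\frac\beta h\quad(\ep_i=1),\qquad \alpha_i(t)=rs_i\sin\frac{\pi-\beta}h\quad(\ep_i=-1).
\]
These points lie in the Coxeter plane, on which $re^{\pm\ii\beta/h}$ are linear coordinates. By the equation defining $s_i$, the product of the simple reflections of sign $1$ acts by $\beta\mapsto-\beta$, and that of sign $-1$ acts by $\beta\mapsto2\pi-\beta$. The invariants of the resulting dihedral group are the polynomials in $r^2$ and $r^h\cos\beta$. So $u_l(t)=\nu_lr^{d_l}$ for $l<n$, and $u_n(t)=\nu_nr^h+\nu' r^h\cos\beta$. We have $\nu'\neq0$ because $t\mapsto u(t)$ is finite, and after rescaling $t$ we may assume $\nu'=-1$. Then $t$ corresponds to the surface $\{f_r=r^hw\}$.

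The value of a positive root at $t$ is a constant times $r$ times a nonzero nonnegative combination of the two sines. So it can vanish only for real $\beta$. For $0\leq\beta\leq\pi$ it vanishes only at an endpoint, and the roots which vanish there are the simple roots of one sign. All claims now follow from (P1) of Appendix~\ref{app:periods}.
\end{proof}

There is a parallel statement for $g$. Write $\cos\beta=\ep'_jw$, and let $\delta_j$ be the $0$-cycle in $g^{-1}(w)$ given by
\[
\Bigl[\cos\frac{\pi j-\beta}{M}\Bigr]-\Bigl[\cos\frac{\pi j+\beta}{M}\Bigr]\quad(M<\infty),\qquad [\pi j+\beta]-[\pi j-\beta]\quad(M=\infty).
\]
It vanishes at $w=\ep'_j$, and the value of $y$ on it is $2s'_jk_M(\ep'_jw)$. Across the cut at $\ep$ it changes to $-\delta_j$ if $\ep'_j=\ep$, and to $\delta_j+\sum_{j'\sim j}\delta_{j'}$ otherwise. Neighbors are always counted with multiplicity.

\begin{defn}
For $\zeta\in\BC$ put $r=\zeta^M$ if $M$ is finite and $r=\zeta$ if $M=\infty$, and put $c=r^{-h}$. The \emph{Chebyshev curve} is the polynomial map $\varphi:\BC\to B$ given by $\varphi(\zeta)=u(r)$.
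\end{defn}

Thus $\varphi(0)=0$ and $X_{\varphi(\zeta)}=\{f_r(x)=g(y)\}$. This threefold is smooth unless $c=\pm1$. At $c=1$ it has a node for each even vertex of $Q$, and at $c=-1$ a node for each odd vertex.

For $\zeta\neq0$ it carries the function $w=r^{-h}f_r(x)=c\,g(y)$. When $\Im c\neq0$ we let $\gamma_{ij}$ be the 3-cycle swept out by $\alpha_i(w)\times\delta_j(w/c)$ as $w$ runs along the segment from $\ep_i$ to $\ep'_jc$. The interior of this segment avoids the cuts of both factors. We also set
\[
\Phi(c)=\int_{w=1}^{c}k_h(w)\,d\bigl(k_M(w/c)\bigr).
\]

\begin{prop}\label{prop:cycles}
For $\Im c\neq0$ the cycles $\gamma_v$, $v\in I\times J$, are a basis of $\Gamma_{\varphi(\zeta)}$. For a fixed constant $\nu\neq0$ their periods are
\begin{equation}\label{eq:periods}
Z(\gamma_{ij})=\nu r\,\widehat Z(\gamma_{ij}),\qquad \widehat Z(\gamma_{ij})=-\ii\,s_is'_j\,\Phi(\ep_i\ep'_jc).
\end{equation}
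Suppose $c$ crosses the real axis away from $0$ and $\pm1$. Let $L$ be the set of even vertices if $c>0$, and of odd vertices if $c<0$. Then the bases on the two sides are exchanged by
\begin{equation}\label{eq:crossing}
\gamma_v\mapsto-\gamma_v\quad(v\in L),\qquad \gamma_v\mapsto\gamma_v+\sum_{v'}\gamma_{v'}\quad(v\notin L).
\end{equation}
Here $v'$ runs over the neighbors of $v$ in the $J$-direction if $|c|<1$, and in the $I$-direction if $|c|>1$.
\end{prop}

\begin{proof}
The critical values $\ep_ir^h-\ep'_j$ of $f_r-g$ are vertices of a parallelogram centered at $0$. The $\gamma_{ij}$ are the vanishing cycles along the straight segments from these values to $0$, so they form a basis by (P2). Up to sign, $\Omega$ is the product of $dy$ with the residue form on the surfaces $\{f_r=r^hw\}$. Integrating over those surfaces first gives \eqref{eq:periods}.

Now let $c$ tend to a point of $(0,1)$. The segments tend to subsets of $[-1,1]$, where $\alpha_i$ does not jump. If $(i,j)$ is even, then $w/c$ tends to the cut at $\ep'_j$, from opposite sides for the two signs of $\Im c$. So $\gamma_{ij}$ changes sign. If $(i,j)$ is odd, then $w/c$ tends to the cut at $-\ep'_j$ exactly over the part of the segment from $\ep_i$ to $\ep_ic$. There $\delta_j$ jumps by $\sum_{j'\sim j}\delta_{j'}$, which adds $\sum_{j'\sim j}\gamma_{ij'}$ to $\gamma_{ij}$. For $c>1$ the roles of $\alpha_i$ and $\delta_j$ are exchanged, and for $c<0$ so are the two parities.
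\end{proof}

The function $\Phi$ is holomorphic off the real axis and satisfies $\Phi(\bar c)=\overline{\Phi(c)}$. It extends continuously to the closed upper half-plane minus $0$.

\begin{lemma}\label{lem:phi}
On the closed upper half-plane minus $0$ the following hold.
\begin{enumerate}
\item We have $\Re\Phi(c)<0$ unless $c$ is real and positive. We have $\Phi(c)\in-\ii\BR_{>0}$ for $0<c<1$, and $\Phi(c)\in\ii\BR_{>0}$ for $c>1$.
\item As $c\to\infty$, we have $\Phi(c)\sim\ii a\,c^{1/h}$ for some $a>0$.
\item As $c\to0$, we have $\Phi(c)\sim-\ii a'c^{-1/M}$ if $M$ is finite, and $\Phi(c)=-\ii a'\log(1/c)+\ii a''+o(1)$ if $M=\infty$. Here $a'>0$ and $a''\in\BR$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $w$ in the upper half-plane, $k_h(w)=-\tfrac\ii2(2w)^{1/h}+O(1)$. Substituting $w=cw'$ gives (2), with $a=-2^{1/h-1}\int_0^1w'^{1/h}\,dk_M(w')$. Integration by parts gives $\Phi(c)=\int_c^1k_M(w/c)\,dk_h(w)$. For large $w'$ in the lower half-plane, $k_M(w')=\tfrac\ii2(2w')^{1/M}+O(1)$ and $k_\infty(w')=\ii\log2w'+o(1)$. This gives (3).

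We next compute boundary values from the definition of $\Phi$. In each case $w/c$ runs along the real axis from $1/c$ to $1$, approached from below.
\begin{itemize}
\item For $0<c<1$, the factor $k_h(w)$ is positive, and $-\ii k_M(w/c)$ is real and decreases to $0$.
\item For $c>1$, we have $k_h(w)\in-\ii\BR_{>0}$, and $k_M(w/c)$ is real and decreasing.
\item For $-1\leq c<0$, the factor $k_h(w)$ is positive, and $\Re k_M(w/c)$ is nonincreasing and not constant.
\item For $c<-1$, we have $\Re k_h(w)>0$, and $k_M(w/c)$ is real and decreasing.
\end{itemize}
This proves (1) for real $c$. By (2) and (3), the harmonic function $\Re\Phi$ is $o(|c|)$ at $\infty$ and $o(|c|^{-1})$ at $0$. The Phragm\'en-Lindel\"of principle then gives $\Re\Phi<0$ in the interior.
\end{proof}

We will use (2) and (3) through the angle between $\Phi(c)$ and $\Phi(-c)$. As $c\to\infty$ it tends to $\pi-\pi/h$. As $c\to0$ it tends to $\pi-\pi/M$ if $M$ is finite. If $M=\infty$ and $c$ is small, both numbers have size comparable to $\log|1/c|$, and the sum of their real parts tends to $-\pi a'$. So the angle is at most $\pi-a'''/\log|1/c|$ for some $a'''>0$.

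\subsection{Stability Conditions on the Chebyshev Curve}

In this section we construct a family over the Chebyshev curve. We then extend it to a neighborhood of each point of the curve on $\Delta$, and to a neighborhood of infinity.

A \emph{sector} is a connected component of $\{\zeta\neq0:\Im c\neq0\}$. On a sector every $\widehat Z(\gamma_v)$ lies in the open upper half-plane, by Lemma~\ref{lem:phi}. Take any reachable heart $\CA\subset\CD$ whose quiver is identified with $Q$ if $\Im c>0$, and with $Q^{op}$ if $\Im c<0$. Identify the classes of its simple objects $S_v$ with the $\gamma_v$. There is a unique stability condition with heart $\CA$ and central charge $\widehat Z$. Acting on it by a branch of $\log(\nu r)$ gives a lift of the sector to $\CE$, which we call a \emph{standard lift}. Its semistable classes are, up to sign, nonnegative combinations of the $\gamma_v$.

\begin{lemma}\label{lem:cross}
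A standard lift continues across any point of the boundary of its sector with $\zeta\neq0$ and $c\neq\pm1$, and its continuation is a standard lift of the adjacent sector.
\end{lemma}

\begin{proof}
At such a point $\widehat Z(S_v)$ is real and nonzero for $v$ in the set $L$ of Proposition~\ref{prop:cycles}, and lies in the open upper half-plane otherwise. There are no arrows within $L$. By Lemma~\ref{lem:tilt} the lift continues, with heart the tilt of $\CA$ at $L$. The quiver of this heart is the opposite of that of $\CA$.

It remains to compare the classes of its simple objects with \eqref{eq:crossing}. Suppose we start from $\Im c>0$. Lemma~\ref{lem:phi} gives the following.
\[
\begin{array}{c|c|c|c}
 & L & \widehat Z(S_v),\ v\in L & \text{arrows which enter in \eqref{eq:tilt}}\\ \hline
0<c<1 & \text{even} & \text{negative} & \text{out of $L$: the $J$-direction}\\
c>1 & \text{even} & \text{positive} & \text{into $L$: the $I$-direction}\\
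-1<c<0 & \text{odd} & \text{positive} & \text{into $L$: the $J$-direction}\\
c<-1 & \text{odd} & \text{negative} & \text{out of $L$: the $I$-direction}
\end{array}
\]
In each case \eqref{eq:tilt} agrees with \eqref{eq:crossing}. If we start from $\Im c<0$, all signs and all arrows are reversed, and the conclusion is the same.
\end{proof}

\begin{lemma}\label{lem:nodes}
Let $\zeta_1$ be a point with $c=\pm1$, and fix a standard lift of an adjacent sector. There is a neighborhood $N$ of $\varphi(\zeta_1)$ in $B$, and a family over $N\smallsetminus\Delta$, with the following properties. It agrees with the standard lift on the part of the sector near $\zeta_1$, and $\Theta_\psi$ is bounded on it for every $\psi$.
\end{lemma}

\begin{proof}
Let $L$ be the set of vertices indexing the nodes of $X_{\varphi(\zeta_1)}$, and let $\CA$ be the heart of the standard lift. Divide all periods by the value of $\nu r$ at $\zeta_1$. By (P3) the functions $t_k=Z(\gamma_k)$, $k\in L$, are holomorphic on $N$ and define the branches of $\Delta$. We work on the cover of $N\smallsetminus\Delta$ on which the numbers $\arg t_k\in\BR$ are defined, where the lattice is trivialized by the $\gamma_v$. Consider a region of this cover where the $\arg t_k$ are bounded. For $v\notin L$ the period $Z(\gamma_v)$ there tends to a limit as $b\to\varphi(\zeta_1)$, and the limit lies in the open upper half-plane by Lemma~\ref{lem:phi}.

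For $m\in\BZ^L$, let $\CA_m$ be obtained from $\CA$ by tilting $|m_k|$ times at each $S_k$, $k\in L$, so that the objects $S_k[-m_k]$ are simple in it. Its other simple objects have classes $\gamma_v$, $v\notin L$, plus combinations of the $\gamma_k$. For bounded $m$ and small $N$, their central charges therefore lie in a fixed compact subset of the open upper half-plane. Assign the heart $\CA_m$ to the region $m_k\pi<\arg t_k\leq(m_k+1)\pi$. By Lemma~\ref{lem:tilt} this gives a continuous lift to $\CE$ of any prescribed bounded range of arguments, for $N$ small enough.

Along the Chebyshev curve, $t_k/(c\mp1)$ has a nonzero limit at $\zeta_1$, and $\widehat Z(\gamma_k)$ is real when $c$ is. So the new lift agrees with the standard one where $c\mp1$ is small and purely imaginary, and hence on the sector near $\zeta_1$.

Increasing $\arg t_k$ by $2\pi$ changes the heart by the twist in $S_k$. To obtain a family we must check that this twist also accounts for the monodromy of the lattice. Both act by maps $\gamma\mapsto\gamma+\ell_k(\gamma)\gamma_k$, where $\ell_k$ is a linear form vanishing on all $\gamma_{k'}$ with $k'\in L$. The products over $k\in L$ of the two kinds of map agree. Indeed, by Lemma~\ref{lem:cross}, after one turn around $\zeta_1$ on the Chebyshev curve we have tilted twice at $L$, and the simple objects again have the classes $\gamma_v$. Since the $\gamma_k$ are linearly independent, the forms $\ell_k$ agree for each $k$.

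Finally we bound $\Theta_\psi$. Fix a small $\vartheta_0>0$. Since $L$ is finite, there is $\vartheta_1>0$ with the following property. At any point of $N\smallsetminus\Delta$, after a rotation through an angle at most $\vartheta_0$, every $t_k$ makes an angle at least $\vartheta_1$ with the real axis. By Lemma~\ref{lem:tilt} the rotated heart is one of finitely many $\CA_m$. Decreasing $\vartheta_1$, we may assume that the central charges of all its simple objects $S'_v$ make an angle at least $\vartheta_1$ with the real axis. A semistable object $E$ has class $\pm\sum n_v[S'_v]$ with $n_v\geq0$, so
\begin{equation}\label{eq:cone}
|Z(E)|\geq\sin\vartheta_1\sum_v n_v|Z(S'_v)|.
\end{equation}
By (P3), $\Pi_\psi(S'_v)$ is $O(|t_v|)$ for $v\in L$ and is bounded for $v\notin L$. In both cases it is $O(|Z(S'_v)|)$, and the bound follows.
\end{proof}

\begin{thm}\label{thm:curve}
There is a family over $\varphi^{-1}(U)$ which on every sector is given by a standard lift. For every $\rho>0$ there is $R>0$ such that $\varphi(\zeta)+b\in U$ whenever $|\zeta|\geq R$ and $|b|\leq\rho$, and such that the family extends from $b=0$ to this set of pairs $(\zeta,b)$.
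\end{thm}

\begin{proof}
Start from a standard lift with the standard heart of $\CD$. By Lemma~\ref{lem:cross} it continues along every path in $\varphi^{-1}(U)\smallsetminus\{0\}$.

Near $\zeta=0$ the lattice is trivial and there are finitely many sectors. By Lemma~\ref{lem:phi}(2), on each of them the periods $Z(\gamma_v)$ are bounded away from $0$ and span an angle bounded away from $\pi$. So all standard lifts satisfy one support inequality near $\zeta=0$, and by Lemma~\ref{lem:deform} each extends over a disk around $0$. Thus the lift continues along every path in $\varphi^{-1}(U)$.

By Lemma~\ref{lem:nodes}, a small loop around a point with $c=\pm1$ changes any branch of the lift by an element of $\Sph(\CD)$. Conjugates of these loops generate the fundamental group of $\varphi^{-1}(U)$, so we obtain a family.

Now let $\zeta$ be large. Put $p=M+h$ if $M$ is finite and $p=1$ if $M=\infty$. On each sector use the norm $\|\sum n_v\gamma_v\|=(\sum n_v^2)^{1/2}$. By Lemma~\ref{lem:phi}(3) and the angle estimates following it, semistable classes satisfy
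\begin{equation}\label{eq:infsupport}
|Z_{\varphi(\zeta)}(\gamma)|\geq a_0|\zeta|^p\,\|\gamma\|
\end{equation}
for some $a_0>0$. By continuity the same holds on the boundary of the sector. We claim that, uniformly for $|b|\leq\rho$, the threefold $X_{\varphi(\zeta)+b}$ is smooth and
\begin{equation}\label{eq:infchange}
Z_{\varphi(\zeta)+b}(\gamma_v)-Z_{\varphi(\zeta)}(\gamma_v)=O(|\zeta|^{p-1}\log|\zeta|).
\end{equation}

For finite $M$, rescale $x$ by $r$ according to its weights and rescale $y$ by $\zeta^h$. This multiplies periods by $\zeta^{-p}$, and turns $F_{\varphi(\zeta)+b}$ into a multiple of $f_1(x)-2^{M-1}y^M+O(1/\zeta)$, where the error has lower weight. The limiting threefold is smooth, so the claim follows.

For $M=\infty$, rescaling $x$ gives the equation $f(x;u')=c\cos y$ with $u'=u(1)+O(1/\zeta)$. For $u'$ in a fixed small polydisk around $u(1)$, the critical values of $f(-;u')$ stay near $\pm1$. So this threefold is smooth for small $c$. The cycle $\gamma_v$ is swept out by a root over a path in $C$ of length $O(\log|\zeta|)$, along which $c\cos y$ is bounded. By (P1) its period is $O(\log|\zeta|)$ on the polydisk. The Cauchy estimate in $u'$ now gives \eqref{eq:infchange}.

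By \eqref{eq:infsupport}, \eqref{eq:infchange} and Lemma~\ref{lem:deform}, the family continues along each segment from $\varphi(\zeta)$ to $\varphi(\zeta)+b$ once $|\zeta|$ is large.
\end{proof}

\begin{example}\label{ex:origin}
Let $\sigma_0$ be the stability condition at $\zeta=0$. Letting $\zeta$ tend to $0$ within a sector, we see that the heart of its standard lift is the heart $\CP((\theta,\theta+1])$ of $\sigma_0$, where $\pi\theta=\arg(\nu r)$. As $\theta$ increases, this heart changes by tilts at the two parities in turn, with $|c|>1$. So the stable objects of $\sigma_0$ are the simple objects of these hearts. By \eqref{eq:crossing} their classes form one root system of type $G$ for each vertex of $J$. For $G=SL_N$ and $M=\infty$, the two root systems consist of cycles over the right and left halves of the circle $|z|=1$. These are the classes $R_{ij}$ and $L_{ij}$ of the finite webs found in \cite{Wil}.
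\end{example}

\section{Toda Systems and the Hartogs Phenomenon}\label{sec:hartogs}

\subsection{A Maximum Principle for Stable Objects}

In this section $\CD$ may be any triangulated category, with stability conditions taken with respect to a lattice $\Lambda$ of finite rank. The idea is that the ratio of two holomorphic functions of a stable object obeys the maximum principle as long as the object stays stable. When the object decays, one of its factors has at least as large a ratio.

\begin{thm}\label{thm:max}
Let $S$ be a complex manifold, and let $\sigma:S\to\Stab(\CD)$ and $\Pi:S\to\Hom(\Lambda,\BC^m)$ be holomorphic maps. Then
\[
\Theta(s)=\sup\bigl\{\,|\Pi_s(E)|/|Z_s(E)| : E\text{ is $\sigma_s$-semistable}\,\bigr\}
\]
is continuous, and $\log\Theta$ is plurisubharmonic.
\end{thm}

\begin{proof}
If $E$ is semistable with stable factors $E_l$, then $|Z(E)|=\sum|Z(E_l)|$. So for any linear map $\pi$ on $\Lambda$,
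\begin{equation}\label{eq:factors}
|\pi(E)|/|Z(E)|\leq\max_l|\pi(E_l)|/|Z(E_l)|.
\end{equation}
Thus the supremum may be taken over stable objects. Stability is an open condition, so $\Theta$ is lower semicontinuous. If each $\Pi_s$ is injective on $\Lambda_\BR$, then Lemma~\ref{lem:deform} shows that $\Theta$ is also upper semicontinuous. In general, append to $\Pi$ a small multiple of a fixed injective map. As the multiple decreases to $0$, the resulting functions decrease to $\Theta$, and by the support property they converge locally uniformly. So we may assume that $\Theta$ is continuous and positive.

The remaining claim is local, and we may take $S$ to be a small disk around a point $s_0$. Fix a Euclidean norm on $\Lambda_\BR$. By Lemma~\ref{lem:deform} we may assume, for some $K$, that $\|\gamma\|\leq K|Z_{s_0}(\gamma)|$ for every class $\gamma$ which is semistable at some point of $S$. We may also assume that $\|Z_s-Z_{s_0}\|\leq1/4K$ on $S$. The quadratic form $4K^2|Z_{s_0}(\gamma)|^2-\|\gamma\|^2$ is then at least $3\|\gamma\|^2$ on all these classes, and at most $-\frac34\|\gamma\|^2$ on each $\ker Z_s$. Perturbing and rescaling it, we obtain an integer-valued quadratic form $q$ which is positive on all these classes and negative definite on each $\ker Z_s$.

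Suppose $E$ is strictly semistable at $s$, with stable factors $E_l$. The form $q$ is Lorentzian on the subspace $Z_s^{-1}(\BR Z_s(E))$, since it is negative definite on the hyperplane $\ker Z_s$ of that subspace. The classes of the $E_l$ lie on one side of this hyperplane, hence in one component of the positive cone. Their mutual products are therefore positive, and
\begin{equation}\label{eq:descent}
q(E_l)<q(E).
\end{equation}

To prove that $\log\Theta$ is subharmonic it suffices to show, for each closed disk $D\subset S$ and each polynomial $P$, that $|e^P|\Theta$ attains its maximum over $D$ on $\partial D$. We absorb $e^P$ into $\Pi$. Let $\mu$ be the maximum of $\Theta$ on $\partial D$, and suppose that $\Theta>\mu$ somewhere in $D$. Then, for the composition $\pi$ of $\Pi$ with some unit covector, there is an object $E$ which is semistable at some $s\in D$ and satisfies $|\pi_s(E)|>\mu|Z_s(E)|$. Fix $\pi$, and choose such an $E$ with $q(E)$ minimal.

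The set of points of $D$ where $E$ is semistable is compact. Let $D'$ be its subset on which $|\pi_s(E)/Z_s(E)|$ is largest. Then $D'$ is closed, nonempty, and disjoint from $\partial D$. If $E$ is stable at a point of $D'$, it is stable nearby, so the holomorphic function $\pi(E)/Z(E)$ is constant nearby and the point is interior to $D'$. Since $D$ is connected, $E$ must be strictly semistable at some point of $D'$. By \eqref{eq:factors} and \eqref{eq:descent}, one of its stable factors there contradicts the minimality of $q(E)$.
\end{proof}

\subsection{Periods near the Discriminant}

In this section we show that periods change slowly along paths which run parallel to $\Delta$. This will allow us to deform a family over a punctured disk uniformly up to the punctures. Call $b\in B$ \emph{ordinary} if $b\in U$, or if $b$ is a smooth point of $\Delta$ and all singularities of $X_b$ are nodes. The ordinary points form a Zariski open subset of $B$.

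\begin{lemma}\label{lem:GM}
Let $\CK$ be a compact set of ordinary points. There is a finite list $\Psi$, containing $1$, with the following properties.
\begin{enumerate}
\item Near each point of $\CK$, every $\Pi_\psi$ is a linear combination of the entries of $\Pi_\Psi$ with coefficients holomorphic on $B$. For $b\in\CK\smallsetminus\Delta$, the function $|\Pi_\Psi|$ is a norm on $\Gamma_b\otimes\BR$.
\item There is a constant $A$ such that, along any smooth path $b(t)$ in $\CK\smallsetminus\Delta$ and for any flat class $\gamma$,
\[
\Bigl|\frac d{dt}\Pi_\Psi(\gamma)\Bigr|\leq A\Bigl(|\dot b|+\Bigl|\frac d{dt}\log\dd(b)\Bigr|\Bigr)|\Pi_\Psi(\gamma)|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (P3), near an ordinary point all the $\Pi_\psi$ are sections of one free $\CO_B$-module of finite rank, namely the canonical extension of $\Gamma^\vee\otimes\CO_U$. An increasing chain of coherent subsheaves of a coherent analytic sheaf is locally stationary \cite{GR}. So finitely many $\Pi_\psi$ generate all the others near $\CK$. For $b\in U$ the forms $\psi\Omega$ span $H^3(X_b,\BC)$, by the algebraic de Rham theorem. This proves (1).

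Let $\CO$ be the analytic local ring of $B$ at a point $b_1\in\CK$, and let $\xi$ be a germ of holomorphic vector field tangent to $\Delta$. The quotient of $\CO(Y)\otimes\CO$ by the derivatives of $F$ along $Y$ is finite over $\CO$. It is the product of its local rings at the critical points of $F_{b_1}$. At a critical point off $X_{b_1}$, the function $F$ is a unit. At a node the local ring is $\CO$, and $F$ and $\xi F$ map to the critical value $\tau$ and to $\xi\tau$. Since $\tau$ is a local equation for $\Delta$, it divides $\xi\tau$. Hence
\[
\xi F=aF+\eta F,
\]
where $a$ is a function and $\eta$ a vector field on $Y$, both algebraic with coefficients in $\CO$. Write $\Pi_\psi(\gamma)$ as the integral of $\psi\,dx\wedge dy/2\pi\ii F$ over a tube around $\gamma$. Differentiating and integrating by parts gives
\[
\xi\,\Pi_\psi=-\Pi_{a\psi+\operatorname{div}(\psi\eta)}.
\]
By (1), we conclude that $\xi\,\Pi_\Psi=A_\xi\Pi_\Psi$ for a matrix $A_\xi$ holomorphic at $b_1$.

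If $b_1\in\Delta$, extend $\dd$ to a system of local coordinates. Then $\dot b$ is a combination of $\dd\,\partial/\partial\dd$ and the other coordinate vector fields, with coefficients $O(|\dot b|+|\frac d{dt}\log\dd|)$. If $b_1\in U$, any coordinate vector fields will do. Now (2) follows by compactness.
\end{proof}

\subsection{Periods are Central Charges}

In this section we sweep out $B$ by translates of the Chebyshev curve and prove the main result.

\begin{thm}\label{thm:main}
Let $\widetilde U$ be the universal cover of $U=B\smallsetminus\Delta$. There is a holomorphic map $\sigma:\widetilde U\to\Stab(\CD)$, and an isomorphism over $\widetilde U$ between $K_0(\CD)$ and the local system $H_3(X_b,\BZ)$, with the following properties.
\begin{enumerate}
\item The central charge of $\sigma_b$ is $\gamma\mapsto\int_\gamma\Omega$.
\item Each deck transformation of $\widetilde U$ acts on $\sigma$ and on this isomorphism by a product of spherical twists.
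\item For every regular function $\psi$ on $Y$ and every $\rho>0$ there is a constant $C_{\psi,\rho}$ such that
\[
\Bigl|\int_{[E]}\psi\,\Omega\Bigr|\leq C_{\psi,\rho}\Bigl|\int_{[E]}\Omega\Bigr|
\]
for all $b\in U$ with $|b|<\rho$ and all $\sigma_b$-semistable $E$.
\end{enumerate}
Along the Chebyshev curve, $\sigma$ is the family of Theorem~\ref{thm:curve}.
\end{thm}

\begin{proof}
We construct a family over $U$ on which each $\Theta_\psi$ is bounded on bounded sets. Such a family lifts to a map $\widetilde U\to\CE$, and this map has the stated properties.

For $b\in B$ let $C_b=\{\zeta:\varphi(\zeta)+b\in U\}$. Its punctures are the roots of the polynomial $\dd(\varphi(\zeta)+b)$. Theorem~\ref{thm:curve} provides a family over the part of $C_b$ near infinity. Call $b$ \emph{good} if this family extends over $C_b$, and every $\Theta_\psi$ is bounded near the punctures. The extension is unique when it exists.

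\emph{Step 1: small $b$ are good.} Choose disjoint small disks around the punctures of $C_0$. For small $b$, the map $\varphi+b$ takes these disks into the neighborhoods $N$ of Lemma~\ref{lem:nodes}, and we pull back the families constructed there. Outside smaller concentric disks and inside a large circle, the family over $C_0$ deforms to $C_b$ by compactness. These pieces and the family near infinity agree on their overlaps when $b=0$, hence for all small $b$. The bound on $\Theta_\psi$ comes from Lemma~\ref{lem:nodes}.

\emph{Step 2: an a priori bound.} Fix $\rho$, and let $R$ be as in Theorem~\ref{thm:curve}. For a finite list $\Psi$, let $K(\Psi,\rho)$ be the maximum of $\Theta_\Psi$ on the compact set $\{|\zeta|=R,\ |b|\leq\rho\}$. If $b$ is good and $|b|\leq\rho$, then $\Theta_\Psi$ is subharmonic on $C_b$ by Theorem~\ref{thm:max}. It is bounded near the punctures, so they are removable singularities. The maximum principle gives
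\begin{equation}\label{eq:apriori}
\Theta_\Psi\leq K(\Psi,\rho)\qquad\text{on }C_b\cap\{|\zeta|\leq R\}.
\end{equation}

\emph{Step 3: generic $b$ are good.} The hypersurface $\{\dd(\varphi(\zeta)+b)=0\}$ in $\BC\times B$ is reduced. By Theorem~\ref{thm:curve} it is proper, hence finite, over $B$. So the set $B^\circ$ of those $b$ for which all roots are simple and lie over ordinary points is Zariski open. It is nonempty. Indeed the roots are simple for generic $b$, and for small $b$ the corresponding threefolds have only nodes.

Let $b(t)$, $0\leq t\leq1$, be a smooth path in $B^\circ$ which starts at a good point. Choose $\rho$ larger than every $|b(t)|$. The set
\[
\CK=\{\varphi(\zeta)+b(t):|\zeta|\leq R,\ 0\leq t\leq1\}
\]
is compact and consists of ordinary points. Let $\Psi$ be as in Lemma~\ref{lem:GM}, and put $K=K(\Psi,\rho)\geq1$.

The punctures $\zeta_k(t)$ of $C_{b(t)}$ are distinct and move smoothly. Choose a smooth time-dependent vector field supported in $|\zeta|<R$ which equals the constant $\dot\zeta_k(t)$ near $\zeta_k(t)$. Its flow identifies the surfaces $C_{b(t)}$ with one another. Each trajectory $\zeta(t)$ in $|\zeta|\leq R$ gives a path $\varphi(\zeta(t))+b(t)$ in $\CK\smallsetminus\Delta$. The speed of these paths is uniformly bounded, and so is the derivative of $\log\dd$ along them. To see the latter, note that near a puncture $\dd(\varphi(\zeta)+b(t))$ is $\zeta-\zeta_k(t)$ times a nonvanishing smooth function, and that $\zeta(t)-\zeta_k(t)$ is constant along trajectories there. By Lemma~\ref{lem:GM} and Gr\"onwall's inequality, there is $\epsilon>0$ such that along every trajectory
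\begin{equation}\label{eq:step}
|\Pi_{\Psi,t}(\gamma)-\Pi_{\Psi,t_0}(\gamma)|\leq\frac1{2K}|\Pi_{\Psi,t_0}(\gamma)|\qquad\text{whenever }|t-t_0|\leq\epsilon.
\end{equation}

Suppose $b(t_0)$ is good and $|t-t_0|\leq\epsilon$. By \eqref{eq:apriori} and \eqref{eq:step}, Lemma~\ref{lem:deform} applies along every trajectory, with the norm $|\Pi_{\Psi,t_0}|$. So the family over $C_{b(t_0)}$ can be carried along the flow to a family over $C_{b(t)}$, and on it $\Theta_\Psi\leq3K$ for $|\zeta|\leq R$. The flow fixes the circle $|\zeta|=R$, so this family agrees with the one near infinity. By Lemma~\ref{lem:GM}(1), every $\Theta_\psi$ is bounded near the punctures. Thus $b(t)$ is good. Since $\epsilon$ does not depend on $t_0$, the endpoint $b(1)$ is good. The set $B^\circ$ is connected and contains good points by Step 1, so all its points are good.

\emph{Step 4: evaluation at $\zeta=0$.} Recall that $\varphi(0)=0$. For $b\in B^\circ\cap U$, take the value at $\zeta=0$ of the family over $C_b$. This value is obtained by continuation from the circle $|\zeta|=R$ along a path in $C_b$, and the same path serves for nearby $b$. So these values form a family over $B^\circ\cap U$. By \eqref{eq:apriori} it satisfies $\Theta_\Psi\leq K(\Psi,\rho)$ for $|b|\leq\rho$ and for every $\Psi$.

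Let $b_1\in U$, and choose $\Psi$ for which $|\Pi_\Psi|$ is a norm at $b_1$. The bound on $\Theta_\Psi$ and Lemma~\ref{lem:deform} show that the stability condition at any point of $B^\circ$ close enough to $b_1$ extends over a fixed ball around $b_1$. This extension agrees with our family on the intersection of the ball with $B^\circ$, which is connected and dense. So the family extends over $U$, and the bounds on $\Theta_\psi$ persist by continuity.

By Step 1, the family so obtained agrees at $b=0$ with that of Theorem~\ref{thm:curve}. Hence the two agree along the whole Chebyshev curve.
\end{proof}

\begin{corollary}\label{cor:massless}
Let $b_1\in\Delta$ be an ordinary point. There is $m>0$ such that the following holds for all $b\in U$ near $b_1$. The vanishing cycle of each node of $X_{b_1}$ is, up to sign, the class of a $\sigma_b$-stable spherical object. The shifts of these objects are the only $\sigma_b$-stable objects with $|Z_b|<m$.
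\end{corollary}

\begin{proof}
Let $\Delta_1$ be the irreducible component of $\Delta$ through $b_1$. The hypersurface $\{\varphi(\zeta)+b\in\Delta_1\}$ is finite over $B$, hence surjects onto it. So $\Delta_1$ meets the Chebyshev curve, and it contains an ordinary point $b_2$ in one of the neighborhoods $N$ of Lemma~\ref{lem:nodes}. Over $N\smallsetminus\Delta$ our family is the one constructed in that lemma. Let $L_0$ be the set of $k$ with $t_k(b_2)=0$, and let $\CD_0$ be the triangulated subcategory generated by the $S_k$ with $k\in L_0$. Near $b_2$ these $S_k$ are stable. By \eqref{eq:cone} there is $m_0>0$ such that, near $b_2$, every semistable object with $|Z|<m_0$ lies in $\CD_0$.

Join $b_2$ to $b_1$ by a path of ordinary points of $\Delta_1$. Any $b\in U$ near $b_1$ is then joined to a point near $b_2$ by a nearby path of bounded speed on which $\dd$ is constant. By Theorem~\ref{thm:main}(3) and Lemma~\ref{lem:GM}, this path can be cut into a number $p$ of steps, independent of $b$, to each of which the last part of Lemma~\ref{lem:deform} applies. So anywhere on the path, a stable object with $|Z|<m=2^{-p}m_0$ lies in $\CD_0$.

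The $S_k$ are mutually orthogonal, so $\CD_0$ is the direct sum of the categories they generate separately. Each stable object of $\CD_0$ therefore has class a multiple of some $[S_k]$. Along the path $Z(S_k)=O(|\dd(b)|)$, which is less than $m$ in modulus for $b$ near $b_1$. Thus $S_k$ cannot become strictly semistable, since its stable factors would lie in $\CD_0$ and its class is primitive. Finally, every object generated by $S_k$ is filtered by shifts of $S_k$ in order of decreasing phase. So the only stable ones are these shifts.
\end{proof}

\appendix
\section{Background on Stability Conditions}\label{app:stab}

In this appendix we fix conventions and state the facts about stability conditions used above. All stability conditions $(Z,\CP)$ satisfy the support property \cite{KS08}: for a norm on the real span of the charge lattice there is $K$ with $\|\gamma\|\leq K|Z(\gamma)|$ for all semistable classes $\gamma$. They form a complex manifold $\Stab(\CD)$, on which the central charge is a local coordinate \cite{Bri}. The group $\BC$ acts on it, with $z$ multiplying $Z$ by $e^z$. For a fixed object, stability is an open condition and semistability a closed one. A semistable object has a finite filtration by stable objects of the same phase.

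\begin{lemma}\label{lem:deform}
Let $\|\cdot\|$ be a Euclidean norm, and suppose $\|\gamma\|\leq K|Z(\gamma)|$ for all $\sigma$-semistable classes. Then the ball $\|Z'-Z\|<1/K$ lifts uniquely to a continuous family of stability conditions $\sigma'$ through $\sigma$. Every $\sigma'$-semistable class satisfies $\|\gamma\|\leq K|Z(\gamma)|$, and hence
\[
|Z'(\gamma)|\geq(1/K-\|Z'-Z\|)\,\|\gamma\|.
\]
If $\|Z'-Z\|<1/10K$, then every $\sigma'$-semistable object $E$ is an iterated extension of $\sigma$-stable objects $E_l$ with $|Z(E_l)|\leq2|Z'(E)|$.
\end{lemma}

\begin{proof}
The quadratic form $K^2|Z|^2-\|\cdot\|^2$ is nonnegative on $\sigma$-semistable classes, and is negative definite on $\ker Z'$ for each $Z'$ in the ball. The first two claims are then the deformation theorem in the form given in \cite[Proposition~A.5]{BMS} and \cite[Theorem~1.2]{Bay}. For the last, \cite[Theorem~7.1]{Bri} shows that each $Z(E_l)$ makes an angle at most $\arcsin(1/10)$ with $Z'(E)$. Moreover $|Z'(E_l)-Z(E_l)|<|Z(E_l)|/10$. The claim follows from $Z'(E)=\sum Z'(E_l)$.
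\end{proof}

The category $\CD$ of a quiver with nondegenerate potential is the derived category of dg modules with finite-dimensional cohomology over its complete Ginzburg algebra. We refer to \cite{KY} and \cite[Section~7]{BS} for the following facts. The category $\CD$ has a standard heart of finite length, whose simple objects $S_v$ are spherical and form a basis of $K_0(\CD)$. With our conventions, $\ext^1(S_v,S_{v'})$ is the number of arrows $v\to v'$. Such a heart has two tilts at each simple object $S$, in which $S$ is replaced by $S[-1]$ and by $S[1]$. The other simple objects of these tilts have classes
\begin{equation}\label{eq:tilt}
[S_v]+\ext^1(S,S_v)[S]\qquad\text{and}\qquad[S_v]+\ext^1(S_v,S)[S],
\end{equation}
respectively. Both tilts are hearts of the same kind, with the mutated quiver, and the spherical twist in $S$ takes the second to the first. A heart is \emph{reachable} if it is obtained from the standard one by such tilts. A central charge which takes its simple objects to the upper half-plane, or to the negative real axis, determines a unique stability condition with that heart.

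\begin{lemma}\label{lem:tilt}
Let $L$ be a set of simple objects of a reachable heart $\CA$ with no arrows between them. Let $\sigma$ have heart $\CA$, with $Z(S)<0$ for $S\in L$ and $\Im Z>0$ on the other simple objects. Then each $\sigma'$ near $\sigma$ has as its heart the tilt of $\CA$ in which $S$ is replaced by $S[-1]$ for those $S\in L$ with $\Im Z'(S)<0$.
\end{lemma}

\begin{proof}
The objects of $L$ generate $\CP(1)$, and remain stable near $\sigma$. The other simple objects of the tilted heart lie in $\CA$ and receive no nonzero maps from objects of $L$. So they lie in $\CP((0,1))$, which is an open condition. Thus the tilted heart is contained in the heart of $\sigma'$, and hence equals it.
\end{proof}

Crossings of the positive real axis are covered by the same lemma, applied to the heart which contains $S[1]$ in place of $S$.

\section{Background on Vanishing Cycles and Periods}\label{app:periods}

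In this appendix we state the classical facts about the surfaces $\{f(x;u)=0\}$ and the threefolds $X_b$ which we use.

\begin{enumerate}
\item[(P1)] There is a graded isomorphism $t\mapsto u(t)$ from the quotient of $\fh$ by the Weyl group to the base of the versal deformation \cite{Loo}. The singularities of the surface $\{f(x;u(t))=0\}$ have the types of the components of the root subsystem vanishing at $t$. For regular $t$, the group $H_2$ of the surface is identified with the root lattice, compatibly with the Weyl group, and the vanishing cycles are the roots. The period of $\Res(dx/f)$ over $\alpha$ is a fixed nonzero constant times $\alpha(t)$.

\item[(P2)] The functions $F_b$ are tame, uniformly for bounded $b$, and their critical locus is finite over $B$. For finite $M$ this holds because their leading weighted homogeneous part is fixed and has an isolated critical point. For $M=\infty$ it holds because $F_b$ is the sum of such a polynomial in $x$ and of $-\cos y$. Consequently the $\Gamma_b$ form a local system on $U$, and $Y$ is obtained from a smooth fiber by attaching Lefschetz thimbles \cite{Bro}. Since $H_3(Y)=H_4(Y)=0$, a distinguished collection of vanishing cycles is a basis of $\Gamma_b$.

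\item[(P3)] Suppose the only singularities of $X_{b_1}$ are nodes, with vanishing cycles $\gamma_k$. Near $b_1$, the periods $\Pi_\psi(\gamma_k)$ are holomorphic and are divisible by the corresponding critical values. For $\psi=1$ the quotient is a unit, so the functions $t_k=Z(\gamma_k)$ define the branches of $\Delta$. The monodromy around $t_k=0$ is a Picard-Lefschetz transformation $\gamma\mapsto\gamma+\ell_k(\gamma)\gamma_k$, where $\ell_k$ vanishes on all the $\gamma_{k'}$. For any flat class $\gamma$, the function
\[
\Pi_\psi(\gamma)-\frac1{2\pi\ii}\sum_k\ell_k(\gamma)\,\Pi_\psi(\gamma_k)\log t_k
\]
is holomorphic near $b_1$. See \cite{AGV}.
\end{enumerate}

\end{document}
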